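\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\E{\mathcal{E}}
\def\U{\mathcal{U}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\Ex{\mathbb{E}}

\begin{document}

\title[Tight bounds for all pivot rules]{Tight bounds for all pivot rules on polytope abstractions with dimension reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a constant factor in the exponent, how many steps the best pivot rule needs when it may rely only on monotone dimension reduction. In dimension $d$ with $n$ symbols, where $d^2\le n\le e^{d/4}$, the answer is $2^{\Theta(\sqrt{d\log n})}$ for randomized rules and $n^{\Theta(d)}$ for deterministic rules. So Kalai's subexponential bound is optimal in this abstraction, and it cannot be derandomized.
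\end{abstract}

\maketitle

\section{Introduction}

Diameters of polytopes are studied largely because they limit the speed of the simplex algorithm. Kalai and Kleitman~\cite{KK} proved that a $d$-polyhedron with $n$ facets has diameter $n^{O(\log d)}$. Santos~\cite{Santos} disproved the Hirsch Conjecture, and OpenAI has recently reported polytopes whose diameter outgrows every power of $n$ (see the account in~\cite{CW}). The known pivot rules are far slower than the Kalai--Kleitman bound. Kalai~\cite{Kalai} and Matou\v{s}ek, Sharir, and Welzl~\cite{MSW} found randomized rules with subexponential running time. Kalai's bound on the expected number of pivots is $2^{O(\sqrt{d\log n})}$, and it was refined by Hansen and Zwick~\cite{HZ}. We know of no subexponential deterministic rule.

These upper bounds use very little geometry. They rest on the fact that a vertex which is not optimal in a face can be improved inside that face. Abstractions built on such facts go back to Adler, Dantzig, and Saigal~\cite{AD,AS}. Eisenbrand, H\"ahnle, Razborov, and Rothvo\ss{}~\cite{EHRR} asked how much can be proved from the connectivity of faces alone, a property that Kim~\cite{Kim} calls dimension reduction. Bogart and Kim~\cite{BK} showed that it allows almost quadratic diameter even together with strong adjacency and endpoint count. The corresponding question for the simplex algorithm itself is how fast a pivot rule can be if this is all it relies on. Diameters cannot settle that question, since they are always quasi-polynomial.

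Larger lower bounds are known for particular rules or classes of rules. Matou\v{s}ek~\cite{Mat}, Matou\v{s}ek and Szab\'o~\cite{MS}, and Thomas~\cite{Thomas} give abstract examples, and \cite{FHZ,Black,DLMM} give linear programs. The closest earlier results that apply to all algorithms are two. Schurr and Szab\'o~\cite{SS} proved an almost quadratic deterministic lower bound on abstract cubes. G\"artner~\cite{Gartner} proved an exponential deterministic lower bound for abstract optimization problems, in which optimality need not be detectable by pivots.

This paper answers the question for all pivot rules, with unlimited memory and computing power. Theorem~\ref{thm:summary} states that for $d^2\le n\le e^{d/4}$ the best randomized rule takes $2^{\Theta(\sqrt{d\log n})}$ expected pivots and the best deterministic rule takes $n^{\Theta(d)}$. Our programs are LP-type problems in the sense of Sharir and Welzl~\cite{SW}. The deterministic bound holds for arbitrary algorithms as well as pivot rules, and it shows that LP-type problems of combinatorial dimension $\delta$ have no deterministic algorithm using $2^{o(\delta)}$ primitive operations.

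The results have three limits. They concern the abstraction and not polytopes; in particular, our programs do not satisfy endpoint count. The randomized lower bound uses objective functions with ties, which the LP-type axioms allow and which cannot always be perturbed away~\cite{MSk}. That bound also does not cover algorithms that inspect neighbors before moving or return to earlier vertices.

Section~\ref{sec:def} gives definitions and two general constructions. Section~\ref{sec:det} contains a short construction against deterministic algorithms. Section~\ref{sec:rand} contains the main construction, against randomized rules. Section~\ref{sec:upper} supplies the matching rule and summarizes the results. Appendix~\ref{sec:app} proves an estimate on random sets.

\section{Definitions and Preliminary Constructions}\label{sec:def}

Let $[n]$ be a set of \emph{symbols} and let $\A\subseteq\binom{[n]}{d}$, where $d\ge2$. A \emph{face} is a subset of a member of $\A$, and a \emph{ridge} is a face of size $d-1$. We write $F+x$ and $F-x$ for $F\cup\{x\}$ and $F\setminus\{x\}$. Extend a function $\varphi:\A\to\mathbb{R}$ to faces, and define the \emph{improving set} of $A\in\A$, by
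\[
\varphi(F)=\max\{\varphi(A):F\subseteq A\in\A\},\qquad V(A)=\{a\in A:\varphi(A-a)>\varphi(A)\}.
\]
We call $\varphi$ an \emph{objective function} if it has the following property.
\begin{itemize}
\item \textbf{monotone dimension reduction:} $\varphi(V(A))=\varphi(A)$ for every $A\in\A$.
\end{itemize}
Equivalently, if $F\subseteq A$ and $\varphi(A)<\varphi(F)$, then $V(A)$ has an element outside $F$. A linear function on a simple polytope has this property when each vertex is recorded as the set of facets through it.

\begin{definition}
A \emph{program} consists of an objective function $\varphi$, a starting set $A_0\in\A$, and, for each ridge $R$, a set $\sigma(R)\in\A$ with $R\subset\sigma(R)$ and $\varphi(\sigma(R))=\varphi(R)$. A \emph{pivot} at $A$ on a symbol $a\in V(A)$ moves to $\sigma(A-a)$. A \emph{pivot rule} is told $A$, $\varphi(A)$, and $V(A)$ for each set $A$ that it visits. It chooses the next symbol $a$ as an arbitrary, possibly random, function of everything it has been told, and it stops when $V(A)=\emptyset$.
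\end{definition}

We will build objective functions from a function $\psi$ on faces together with a subset $C(F)\subseteq F$ for each face, called its \emph{core}. Two properties are needed.
\begin{itemize}
\item \textbf{core property:} If $F'\subseteq F$, then $\psi(F')\ge\psi(F)$, with equality if and only if $C(F)\subseteq F'$.
\item \textbf{extension:} If $|F|<d$, then $\psi(F+x)=\psi(F)$ for some $x\notin F$.
\end{itemize}
Under the core property, $C(F)$ is the smallest subset of $F$ with the same value. Hence nested sets of equal value have equal cores.

\begin{lemma}\label{lem:core}
If $(\psi,C)$ has the core property and extension, then the restriction $\varphi$ of $\psi$ to $\A$ is an objective function, $\varphi(F)=\psi(F)$ for all faces, and $V(A)=C(A)$. Conversely, every objective function arises in this way.
\end{lemma}

\begin{proof}
By extension, each face lies in a $d$-set of the same value, and by the core property no $d$-set containing it has a larger value. So $\varphi=\psi$ on faces. The core property then gives $V(A)=C(A)$ and $\varphi(V(A))=\varphi(A)$.

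Conversely, given $F$, take $A\supseteq F$ with $\varphi(A)=\varphi(F)$ and put $C(F)=V(A)$. A subset of $A$ that contains $V(A)$ has value $\varphi(A)$. A subset that omits some $a\in V(A)$ has value at least $\varphi(A-a)>\varphi(A)$. This gives $C(F)\subseteq F$ and the core property, and $A$ provides extension.
\end{proof}

The next two remarks relate programs to earlier abstractions. First, take the level sets of $\varphi$ as vertices, and join two of them when they contain $d$-sets with a common ridge. The result is a subset partition graph with strong adjacency in the sense of~\cite{Kim,BK}. It has dimension reduction, because from any $A\supseteq F$ we can pivot on symbols outside $F$ until we reach the level $\varphi(F)$. All our constructions have $\A=\binom{[n]}{d}$, so this graph has diameter at most $d$.

Second, put $w(G)=\varphi([n]\setminus G)$, with $w(G)=-\infty$ if $[n]\setminus G$ is not a face. Then $w$ is monotone. When $w(G)$ is finite, the constraints $h$ with $w(G+h)>w(G)$ are the elements of $C([n]\setminus G)$. So nested sets of equal finite value have the same violators, and $w$ is an LP-type problem~\cite{SW,MSW}. Its bases are the complements of the members of $\A$, so its combinatorial dimension is $\delta=n-d$. Its violation tests reveal $V(A)$, and its basis computations are our pivots.

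Ties can be removed along any one path, at the cost of $d$ padding symbols.

\begin{lemma}\label{lem:ties}
Let $A_0,\dots,A_m$ be a sequence of pivots in a program on $\binom{[n]}{d}$. There is a program on $\binom{[n+d]}{d}$ with an injective objective function in which the $A_i$ have the same values and improving sets, and the same pivots lead from each $A_i$ to the next.
\end{lemma}

\begin{proof}
Write $[X,Y]=\{S:X\subseteq S\subseteq Y\}$. Group the faces into classes according to the pair $(\varphi(F),C(F))$, and list the classes by increasing value. In each class, with core $X$ say, choose a $d$-set $T$, taking $T=A_i$ if the class contains $A_i$. The interval $[X,T]$ lies in the class.

Let $Z$ be the set of new symbols. Replace each class by the following list of intervals. First come the intervals $[F,F\cup Z]$ for the members $F\notin[X,T]$, by nonincreasing $|F|$. Then come the intervals $[X\cup Y,T\cup Y]$ for $Y\subseteq Z$, by nonincreasing $|Y|$. Passing to a subset never leads to an earlier interval, and the top of every interval has at least $d$ elements.

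Now discard all sets with more than $d$ elements. In an interval with top $W$, assign each remaining set $S$ to the lexicographically first $d$-set in $[S,W]$. The sets assigned to a given $d$-set form an interval, and we list these intervals in decreasing lexicographic order of their tops. It is still true that passing to a subset never leads to an earlier interval.

Give the intervals increasing values, and let the core of a set be the bottom of its interval. The core property and extension hold, and distinct $d$-sets have distinct values. The interval $[V(A_i),A_i]$ has not been split, and it contains the ridge through which $A_i$ was entered. Since the values $\varphi(A_i)$ increase strictly, we may choose the new values to agree with them.
\end{proof}

\section{A Construction Against Deterministic Rules}\label{sec:det}

In this section an algorithm may \emph{query} any face $F$ with $|F|\ge d-1$. It is then told $\varphi(F)$ and $C(F)$, and also $\sigma(F)$ if $F$ is a ridge. This includes both primitive operations for LP-type problems. As in G\"artner's argument~\cite{Gartner}, an adversary declares each queried face to be the worst one remaining. To keep dimension reduction, we split the symbols into two halves and let the untouched half provide extension.

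\begin{theorem}\label{thm:det}
Let $n\ge 6d$ and $q=(n/3d)^{(d-1)/2}$.
\begin{enumerate}
\item Every deterministic algorithm that finds an optimal $d$-set makes at least $q-1$ queries on some program on $\binom{[n]}{d}$.
\item Every deterministic pivot rule makes at least $q-1$ pivots on some program on $\binom{[n]}{d}$ whose objective function is injective.
\end{enumerate}
\end{theorem}

\begin{proof}
We work on $[N]$, where $N=n$ for (1) and $N=n-d$ for (2). Split $[N]$ into sets $H_1,H_2$, each of size at least $n/3$. We maintain families $\B_i\subseteq\binom{H_i}{d}$, initially complete, and write $K_i$ for the collection of subsets of members of $\B_i$. A set $S$ of size at most $d$ is \emph{live} if $S\cap H_i\in K_i$ for both $i$. The sets that are not live are exactly those that have received a value.

When a live face $F$ is queried, choose $i$ with $|F\cap H_i|\ge(d-1)/2$, and delete from $\B_i$ every member containing $F\cap H_i$. Let $X_1,\dots,X_r$ be the sets that leave $K_i$, listed by nonincreasing size. For $j=1,\dots,r$ in turn, give the next unused positive integer as a value to all previously live sets $S$ with $S\cap H_i=X_j$, and put $C(S)=X_j$. In particular $F$ receives a value.

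Each query deletes at most a fraction $(3d/n)^{(d-1)/2}=1/q$ of $\binom{H_i}{d}$. So after fewer than $q$ queries both families are nonempty. We then give all live sets one further value, the largest, and the empty core.

Suppose $S$ received its value from $X_j\subseteq H_i$. A subset of $S$ that contains $X_j$ received the same value. Any other subset meets $H_i$ in a proper subset of $X_j$, and so received its value later. This is the core property. The set $S\setminus H_i$ lay in a member of the other family, which was not changed by that query. If $|S|<d$, adding a further symbol of that member preserves the value. This is extension, and it lets us fix $\sigma(S)$ for a ridge $S$ as soon as $S$ receives its value. Both properties are clear for the sets that stay live. By Lemma~\ref{lem:core} we have a program that is consistent with all answers, and no queried face has the optimal value.

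For (1), treat the output as one more query. For (2), a run with $m$ pivots queries $A_0$ and $m$ ridges. It has therefore not finished if $m+1<q$, and Lemma~\ref{lem:ties} removes the ties.
\end{proof}

Taking $n=6d$ in (1) gives the bound $2^{\Omega(\delta)}$ for LP-type problems stated in the introduction.

\section{A Construction Against Randomized Rules}\label{sec:rand}

The program in this section behaves like a binary counter. Its recursive step is related to the product construction for abstract cubes in~\cite{SS}, and its random set families play a part similar to that of the covering designs in~\cite{EHRR}. We proceed as follows.
\begin{enumerate}
\item We place a test at each node of a binary tree. The value of a face records which tests it passes, and the resulting function has the core property.
\item We supply entering symbols from a pool at each node, which gives extension.
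\item We choose the tests at random, with lower tests easier to pass than higher ones.
\item We show that every rule visits many leaves. To pass a test, the rule must discard symbols. It usually passes the lowest pending test before any higher one, and the symbols it has acquired meanwhile make it fail the new tests that follow.
\end{enumerate}

\subsection{Obtaining the core property}

Take a complete binary tree of height $k$, with its $2^k$ leaves ordered from left to right. Its internal vertices are called \emph{nodes}. A node $v$ has left child $v_0$, right child $v_1$, and height $h(v)\in\{1,\dots,k\}$. It carries a \emph{pool} $Z_v\subseteq[n]$ and a family $\E_v$ of subsets of $[n]$. A set \emph{passes} $v$ if it is empty or is disjoint from some member of $\E_v$, and otherwise it \emph{fails} $v$. Subsets of passing sets pass.

We define $\psi_v(G)$ and $C_v(G)$ for all $G\subseteq[n]$. At a leaf, $\psi_v(G)=0$ and $C_v(G)=\emptyset$. At a node, put $G^\circ=G\setminus Z_v$ and $W=C_{v_0}(G^\circ)$, and distinguish three cases.
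\begin{itemize}
\item \textbf{right turn:} $G^\circ$ passes $v$. Put $C_v(G)=C_{v_1}(G)$ and $\psi_v(G)=(1,\psi_{v_1}(G))$.
\item \textbf{open left turn:} $G^\circ$ fails $v$ and $W$ passes $v$. Put $C_v(G)=G^\circ$.
\item \textbf{closed left turn:} $W$ fails $v$, and hence so does $G^\circ$. Put $C_v(G)=W\cup(G\cap Z_v)$.
\end{itemize}
For both kinds of left turn, put
\[
\psi_v(G)=\bigl(0,\ \psi_{v_0}(G^\circ),\ -|C_v(G)|\bigr).
\]
Values are compared lexicographically, and we identify them with real numbers by a fixed order-preserving map. We write $\psi$ and $C$ for the functions at the root.

\begin{proposition}\label{prop:core}
Each pair $(\psi_v,C_v)$ has the core property.
\end{proposition}

\begin{proof}
We use induction on the height. Let $G'\subseteq G$. If $G$ turns right, then so does $G'$, and the claim follows from the claim at $v_1$.

Suppose $G$ turns left, so that $W\subseteq C_v(G)$. If $W\not\subseteq G'$, then $G'$ either turns right or has a larger second entry, and its value is larger. If $W\subseteq G'$, then $G'\setminus Z_v$ has the same value and core at $v_0$ as $G^\circ$. In that case $G'$ can turn right only if the turn of $G$ is open and $G^\circ\not\subseteq G'$, and then its value is larger, as required. Otherwise $G'$ makes the same kind of left turn as $G$, and $C_v(G')=C_v(G)\cap G'$. Comparing third entries finishes the proof.
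\end{proof}

A set $F$ thus follows a \emph{route} from the root to a leaf, losing the symbols of $Z_v$ at each left turn $v$. If $\psi(F')\ge\psi(F)$, then the leaf of $F'$ is not to the left of the leaf of $F$. If the route has a left turn, we call the last one the \emph{door} of $F$. The set that remains after the door is the \emph{residue} of $F$.

\begin{lemma}\label{lem:residue}
The turn at the door is open, and the residue is nonempty. At every left turn above the door, both tested sets $G^\circ$ and $W$ contain the residue. So does $C(F)$.
\end{lemma}

\begin{proof}
Below the door all turns are to the right, so the core there is empty and passes. Hence the turn at the door is open, and the core at the door is the residue. The residue fails a test, so it is nonempty. As we move up the route, each of the three cases keeps or enlarges the core.
\end{proof}

\subsection{Obtaining extension}

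Fix an order on the subsets of $[n]$. Given $F$, let $u$ be the first open left turn on its route. If there is no left turn, let $u$ be the last leaf and put $Z_u=[n]$. At each right turn $w$ above $u$, let $E_w$ be the first member of $\E_w$ that is disjoint from the set tested there. Such a member exists if $\E_w\neq\emptyset$. Define
\[
X(F)=Z_u\setminus\Bigl(\bigcup_v Z_v\cup\bigcup_w E_w\Bigr),
\]
where $v$ ranges over the left turns above $u$ and $w$ over the right turns above $u$.

\begin{lemma}\label{lem:ext}
If $x\in X(F)$, then $\psi(F+x)=\psi(F)$.
\end{lemma}

\begin{proof}
We show, moving up from $u$, that adding $x$ to the set arriving at a vertex of the route does not change its value there. At $u$ this holds because $x\in Z_u$ and the turn is open, or because $u$ is a leaf. At a right turn $w$, the tested set still avoids $E_w$. A left turn $v$ above $u$ is closed. There the left child gives the same value, and hence the same core $W$, which still fails. Since $x\notin Z_v$, the core and value at $v$ are unchanged.
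\end{proof}

Call the data $(Z_v,\E_v)$ \emph{rich} if every $\E_v$ is nonempty and $|X(F)|\ge d$ for every $F$. For a ridge $R$, let $\sigma(R)=R+x$, where $x$ is the least element of $X(R)\setminus R$, and let $A_0=[d]$. By Lemma~\ref{lem:core}, Proposition~\ref{prop:core}, and Lemma~\ref{lem:ext}, rich data define a program on $\binom{[n]}{d}$.

\subsection{Choosing the tests}

Assume from now on that $d$ is sufficiently large and $d^2\le n\le e^{d/4}$. Put
\begin{equation}\label{eq:param}
k=\Bigl\lfloor\frac{\sqrt{d\ln n}}{32}\Bigr\rfloor,\qquad
\varepsilon=\frac{32k}{d}\le\frac12,\qquad
\rho=\frac1{8k},\qquad
M_v=18^{2k-h(v)}<e^{6k}.
\end{equation}
Let $\mu$ be the distribution of a random subset of $[n]$ that contains each symbol independently with probability $\varepsilon$. We make the following choices independently. Each symbol belongs to $Z_v$ with probability $\rho$, and each $E\subseteq[n]$ belongs to $\E_v$ with probability $1-e^{-M_v\mu(E)}$. Thus, for any fixed collection $\Y$ of subsets of $[n]$,
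\begin{equation}\label{eq:void}
\Pr(\E_v\cap\Y=\emptyset)=e^{-M_v\mu(\Y)}.
\end{equation}
By Lemma~\ref{lem:rich}, the data are rich with probability at least $1-4^{-k}$.

Let $\X(G)=\{E:E\cap G=\emptyset\}$, so that $\mu(\X(G))\le e^{-\varepsilon|G|}$. If $G\neq\emptyset$, then $\E_v\cap\X(G)$ determines which supersets of $G$ pass $v$. If this intersection is empty, all of them fail.

\subsection{Obtaining a long path}

Fix a deterministic pivot rule. We record its \emph{run} as a sequence $R_0,R_1,\dots$, where $R_0=A_0$ and $R_i$ is the ridge used in the $i$th pivot. The visited set $A_i$ has the same value, core, and leaf as $R_i$, and the leaves move weakly to the right. The run makes sense for arbitrary data if we end it whenever $\sigma(R_i)$ is undefined.

For a node $u$, let $\U_u$ be the union of the collections $\X(G)$ over the residues $G$ of those $R_i$ whose door is $u$. Let $\U_u^-$ be the union of the $\U_{u'}$ over the nodes $u'$ in the left subtree of $u$. The next lemma says that a rule cannot explore much before it passes a door, whatever it may have learned about that door earlier.

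\begin{lemma}\label{lem:door}
Fix all the data except $\E_u$ arbitrarily. Then $\Ex\,\mu(\U_u\setminus\U_u^-)\le 1/M_u$.
\end{lemma}

\begin{proof}
We reveal $\E_u$ gradually. Consider the sets $R_i$ whose routes reach $u$, up to the first one that turns right at $u$. No later set contributes to $\U_u$ or $\U_u^-$.

For such an $R_i$, let $G^\circ$ be the set tested at $u$. Follow $G^\circ$ through the left subtree of $u$, and call the set that arrives at a leaf the \emph{probe}. Call the probe \emph{final} if no left turn occurs in that subtree, in which case it equals $G^\circ$. The probe $P$ is determined by $R_i$ and the fixed data. The set $G^\circ$ contains $P$, and by Lemma~\ref{lem:residue} the set $W$ either contains $P$ or is empty. So revealing $\E_u\cap\X(P)$ determines the turn at $u$. If that turn is to the left, it also determines $\psi(R_i)$, $C(R_i)$, $A_i$, and hence $R_{i+1}$. In that case $P$ is the residue of $R_i$, and the door is $u$ exactly when $P$ is final.

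Once a probe is final, all later probes are final, because $R_{i+1}\subset A_i$ and subsets of passing sets pass. Just before the first final probe, we have revealed $\E_u$ on $\U_u^-$ and nowhere else. Condition on this history. From then on, the run turns right at $u$ as soon as a new member of $\E_u$ is found. As long as none is found, it follows a fixed sequence of probes. If $\mu(\U_u\setminus\U_u^-)>s$, then some initial segment of this sequence explores a collection of measure greater than $s$ outside $\U_u^-$, and the shortest such segment finds no member of $\E_u$ there. By \eqref{eq:void} this has probability at most $e^{-M_us}$. Integrating over $s$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:leaf}
For each leaf $\ell$, the probability that the data are rich and the run visits $\ell$ is at least $\frac12e^{-k/4-1}-4^{-k}$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the set of nodes at which the path from the root to $\ell$ turns left. Define the \emph{modified run} by replacing $\E_v$ with the empty family for every $v\in\Lambda$. It is independent of the true families at these nodes. Call a set in this run \emph{early} if its leaf is to the left of $\ell$. Let $R^*$ be the first set that is not early, if there is one, and ignore the run after $R^*$.

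Suppose an early set reaches $v\in\Lambda$. It turns left at $v$, and its door lies in the left subtree of $v$. By Lemma~\ref{lem:residue} the turn at $v$ is closed, and the same holds for the left turns above $v$, which also belong to $\Lambda$. So the symbol added by $\sigma$ is not in $Z_v$.

\emph{Step 1: the rule holds few symbols from the pools of $\Lambda$.}
For $v\in\Lambda$, let $b_v$ be the number of symbols of $Z_v$ in the first set of the run that reaches $v$, with $b_v=0$ if there is no such set. That set is determined without reference to $Z_v$, so $\Ex\,b_v\le\rho d$. Thus $b=\sum_{v\in\Lambda}b_v$ has mean at most $d/8$, and $b\le d/2$ with probability at least $3/4$.

Suppose that $b\le d/2$ and that $R^*$ exists. No symbol of $Z_v$ enters after $v$ is first reached. So at each $v\in\Lambda$ on the route of $R^*$, the tested set $G^\circ$ has at least $d-1-b>0$ symbols and fails. Hence the leaf of $R^*$ is exactly $\ell$, and
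\[
G^*=R^*\setminus\bigcup_{v\in\Lambda}Z_v\qquad\text{satisfies}\qquad|G^*|\ge d/4.
\]

\emph{Step 2: the early residues explore little.}
For $v\in\Lambda$, let $\Y_v$ be the union of the collections $\X(G)$ over the residues $G$ of the early sets that reach $v$. Let $N_v$ be the set of nodes $u$ in the left subtree of $v$ such that every leaf in the left subtree of $u$ is to the left of $\ell$. The doors of these early sets lie in $N_v$. Moreover, $N_v$ is disjoint from $\Lambda$, and with each node it contains all nodes of that node's left subtree. Induction on the height therefore gives
\[
\Y_v\subseteq\bigcup_{u\in N_v}(\U_u\setminus\U_u^-),
\]
where the collections on the right refer to the modified run. The left subtree of $v$ has at most $2^{a-1}$ nodes at distance $a$ from $v$, and each has $M_u=18^aM_v$. By Lemma~\ref{lem:door},
\[
\Ex\,[M_v\,\mu(\Y_v)]\le\sum_{a\ge1}2^{a-1}18^{-a}=\frac1{16}.
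\]
So $\sum_{v\in\Lambda}M_v\,\mu(\Y_v)\le k/4$ with probability at least $3/4$.

\emph{Step 3: the two runs agree.}
With probability at least $1/2$, the bounds of Steps 1 and 2 both hold. Condition on data outside $\{\E_v:v\in\Lambda\}$ for which they do. Put $\Y_v'=\Y_v\cup\X(G^*)$, omitting the second term if $R^*$ does not exist. By \eqref{eq:param},
\[
\sum_{v\in\Lambda}M_v\,\mu(\Y_v')\le\frac k4+k\,e^{6k}e^{-\varepsilon d/4}=\frac k4+ke^{-2k}\le\frac k4+1.
\]
By \eqref{eq:void}, with probability at least $e^{-k/4-1}$ we have $\E_v\cap\Y_v'=\emptyset$ for all $v\in\Lambda$.

Suppose this happens. For an early set, every set tested at a node of $\Lambda$ contains the residue, and so fails the true test as well. Thus each early set has the same route, value, core, and entering symbol under the true data as under the modified data. The rule makes the same choices in both runs. If the true data are rich, the true run cannot end at an early set, whose core is nonempty. So $R^*$ exists and occurs in the true run. The sets $G^\circ$ tested for $R^*$ at the nodes of $\Lambda$ contain $G^*$, so they fail the true tests, and the true leaf of $R^*$ is $\ell$. Subtracting the probability that the data are not rich completes the proof.
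\end{proof}

\begin{theorem}\label{thm:rand}
Let $d$ be sufficiently large and let $d^2\le n\le e^{d/4}$. For every randomized pivot rule there is a program on $\binom{[n]}{d}$ on which the expected number of pivots is at least $(3/2)^{\lfloor\sqrt{d\ln n}/32\rfloor}$.
\end{theorem}

\begin{proof}
Fix the random choices of the rule, and sum Proposition~\ref{prop:leaf} over the $2^k$ leaves. Counting zero when the data are not rich, the expected number of visited leaves is at least
\[
\frac{(2e^{-1/4})^k}{2e}-2^{-k}.
\]
Since $2e^{-1/4}>1.55$, this exceeds $(3/2)^k+1$ for large $k$. Every visited leaf after the first costs a pivot. Averaging over the choices of the rule, we find one rich choice of data that attains the bound.
\end{proof}

\section{A Matching Pivot Rule}\label{sec:upper}

The bound in this section, and the idea of exploring until many facets are found and then optimizing over a random one, are due to Kalai~\cite{Kalai}. We prove it for a variant that follows a single path and tolerates ties, so that the upper and lower bounds concern the same model.

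\begin{proposition}\label{prop:upper}
There is a randomized pivot rule that makes $2^{O(\sqrt{d\log n}+\log n)}$ expected pivots on every program.
\end{proposition}

\begin{proof}
We define a procedure $Q(F,r)$, where $F$ is a subset of the current $d$-set $A$ and $r$ is a power of two. It pivots only on symbols outside $F$, and it ends as soon as $V(A)\subseteq F$. A symbol \emph{appears} if it lies outside $F$ and belongs to a visited set, including the first.

The procedure $Q(F,1)$ pivots arbitrarily. For $r\ge2$, the procedure starts with $S=\emptyset$ and works in rounds. In each round it marks every member of $S$ independently with probability $1/r$. It then runs $Q(F,r/2)$ until one of the following happens, with priority given to the first.
\begin{enumerate}
\item The current set contains a marked symbol $x$. The procedure runs $Q(F+x,r)$ to its end, makes one more pivot outside $F$ if it has not finished, and starts afresh with $S=\emptyset$.
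\item More than $r/2$ symbols have appeared in this round. The procedure adds them to $S$ and begins another round.
\end{enumerate}

For $N\le r=2^j$, let $f(m,j,N)$ be the worst-case expected number of pivots that $Q(F,r)$ begins while at most $N$ symbols have appeared, where $m=d-|F|$. Then $f=0$ if $m=0$ or $N=0$, and $f(m,0,1)\le1$.

Let $m,j,N\ge1$. Consider the rounds before the first fresh start that begin while at most $N$ symbols have appeared. A round ending in case (2) either adds more than $r/4$ new symbols to $S$, or meets more than $r/4$ members of $S$, none of them marked. The second possibility has conditional probability at most $(1-1/r)^{r/4}<4/5$. At most four of the rounds considered can end in any other way, since $|S|\le r$ when each begins. So the expected number of these rounds is at most $20$.

If one of them ends in case (1), let $I\ge1$ be the number of $y\in S$ with $\varphi(F+y)\le\varphi(F+x)$. Otherwise put $I=N$. For $i<N$, the event $I\le i$ requires that in some round one of the $i$ members $y\in S$ with the smallest values $\varphi(F+y)$ is marked. Hence $\Pr(I\le i)\le20i/N$. After the extra pivot the value exceeds $\varphi(F+x)$, so these $I$ symbols, which have already appeared, never appear again. Therefore $f(m,j,N)$ is at most the supremum, over such variables $I$, of
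\[
20f\bigl(m,j-1,\min(N,2^{j-1})\bigr)+f(m-1,j,N)+1+\Ex f(m,j,N-I).
\]

Fix $\beta\ge120$. We have
\[
\Ex(1-I/N)^\beta\le\int_0^1 20t\,\beta(1-t)^{\beta-1}\,dt=\frac{20}{\beta+1},
\qquad\text{and}\qquad
\frac{20}\beta+\Bigl(1-\frac{60}\beta\Bigr)+\frac1\beta+\frac{20}{\beta+1}\le1 .
\]
So induction gives $f(m,j,N)\le\beta^j(1-60/\beta)^{-m}N^\beta$. The rule $Q(\emptyset,2^j)$ with $n\le2^j<2n$ thus makes at most $\beta^{1+\log_2n}e^{120d/\beta}n^\beta$ expected pivots. Take $\beta=120+\sqrt{d/\ln n}$.
\end{proof}

No pivot rule visits a $d$-set twice, so every rule makes fewer than $\binom nd$ pivots. Together with Theorems~\ref{thm:det} and~\ref{thm:rand} and Proposition~\ref{prop:upper}, this gives our main result.

\begin{theorem}\label{thm:summary}
Let $d$ be sufficiently large and let $d^2\le n\le e^{d/4}$. Over programs of dimension $d$ on $n$ symbols, the worst-case expected number of pivots of the best randomized pivot rule is $2^{\Theta(\sqrt{d\log n})}$. The worst-case number of pivots of the best deterministic pivot rule is $n^{\Theta(d)}$, even if the objective function is required to be injective.
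\end{theorem}

A faster pivot rule for polytopes must therefore use more than monotone dimension reduction, or must obtain more information than the values and improving sets along its path. We do not know whether Theorem~\ref{thm:rand} remains true for injective objective functions, or for families with endpoint count.

\appendix

\section{Random families of sets}\label{sec:app}

\begin{lemma}\label{lem:rich}
With the parameters \eqref{eq:param}, for $d$ sufficiently large and $d^2\le n\le e^{d/4}$, the random data are rich with probability at least $1-4^{-k}$.
\end{lemma}

\begin{proof}
By \eqref{eq:void}, the probability that some $\E_v$ is empty is at most $2^k\exp(-18^k)$.

A set $X(F)$ is specified by the vertex $u$, for which there are $2^k$ possibilities, and by one set $E_w\in\E_w$ for each right turn $w$ above $u$. Fix $u$. A given tuple $(E_w)$ is present with probability at most $\prod_wM_w\mu(E_w)$, independently of the pools. So the probability that some present tuple gives a set of size less than $d$ is at most $e^{6k^2}p$, where $p$ is the probability of size less than $d$ when the $E_w$ are independent samples from $\mu$.

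In that experiment the size is binomial. Since $\varepsilon\le1/2$, its mean is at least
\[
n\rho(1-\rho)^k(1-\varepsilon)^k\ \ge\ \frac{7n}{64k}\,e^{-64k^2/d}\ \ge\ \frac{n^{15/16}}{10k}=:\lambda .
\]
Because $d\le\sqrt n$, both $kd$ and $k^3$ are at most $n^{3/4}(\ln n)^{3/2}$. Hence $\lambda\ge2d$ and $\lambda\ge80k^2$ for large $d$. The Chernoff bound gives $p\le e^{-\lambda/8}\le e^{-10k^2}$. The total failure probability is at most $2^k\exp(-18^k)+2^ke^{-4k^2}\le4^{-k}$.
\end{proof}

\end{document}
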